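\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\title[Double character sums over arbitrary sets]{Double character sums over arbitrary sets\\ with prime power moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Paley graph conjecture predicts cancellation in the double sum of $\chi(a+b)$ over two arbitrary sets of size $q^\eps$, where $\chi$ is a character to a prime modulus $q$. We establish such cancellation for moduli $q=p^\gamma$ with a large exponent $\gamma$. For any two sets of integers of polynomial size, it holds for all primitive characters outside a small set of exceptional primes $p$. For an individual modulus, it holds whenever the sets do not concentrate in residue classes. The proof combines the method of Postnikov and Korobov with a mean value theorem of Vinogradov's type for sets of arbitrarily small dimension.
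\end{abstract}

\maketitle

\section{Introduction}

Let $\chi$ be a primitive Dirichlet character modulo $q$. For finite sets $\cA,\cB\subseteq\ZZ$ and complex weights with $|\alpha_a|,|\beta_b|\le1$, put
$$
S_\chi(\cA,\cB)=\sum_{a\in\cA}\sum_{b\in\cB}\alpha_a\beta_b\,\chi(a+b).
$$
If $\cA,\cB\subseteq[1,q]$, expanding $\chi$ in additive characters gives the classical estimate
$$
|S_\chi(\cA,\cB)|\le (q|\cA||\cB|)^{1/2},
$$
which is nontrivial only when $|\cA||\cB|>q$. The \emph{Paley graph conjecture} asserts that for prime $q$ and every $\eps>0$ there is $\delta>0$ with
\begin{equation}\label{eq:paley}
|S_\chi(\cA,\cB)|\le q^{-\delta}|\cA||\cB|\qquad(|\cA|,|\cB|\ge q^\eps)
\end{equation}
once $q$ is large; see~\cite{CYY,SS}.

Karatsuba~\cite[Chapter~VIII, Problem~9]{Kar} has obtained~\eqref{eq:paley} when one of the sets has at least $q^{1/2+\eps}$ elements. Friedlander and Iwaniec~\cite{FI} treat sets of size $q^{11/24+\eps}$ that lie in intervals of length $q^{1/2}$, while Chang~\cite{Chang} and Schoen and Shkredov~\cite{SS} treat sets of small doubling. The polynomial method has led to bounds on cliques in the Paley graph~\cite{HP}, and a very recent preprint~\cite{Clique} passes the square-root barrier with the bound $O(q^{2/5})$ for the clique number. For small $\eps$ the conjecture is open.

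When $q=p^\gamma$ is a high prime power, the formula of Postnikov~\cite{Post} turns $\chi$ into a polynomial phase. Together with Vinogradov's mean value theorem and the double sums of Korobov~\cite{Kor}, this gives strong bounds for sums over very short \emph{intervals}; see~\cite{BS,Gal,Iwan}. These arguments depend on the fullness of the interval, and they do not apply to a sparse set about which nothing else is known.

In this paper we prove the estimate~\eqref{eq:paley} for such moduli, with two complementary formulations. Our bounds
\begin{itemize}
\item apply to sets of size $q^\eps$ for every $\eps>0$, with no additive or multiplicative structure;
\item hold for every primitive character to the given modulus;
\item are uniform in $p$, so that $\gamma$ may be a fixed large integer.
\end{itemize}
To our knowledge, no bound of this kind has been known for characters to prime power moduli. The case of prime moduli is not addressed.

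\section{Main results}

The notations $f\ll g$ and $f=O(g)$ both mean that $|f|\le cg$ for a constant $c$, whose dependence on parameters is shown by subscripts or stated in the text. The letter $p$ denotes a prime, $v_p$ the $p$-adic valuation, and $\ZZ_p$ the ring of $p$-adic integers. We write $\e(t)=e^{2\pi it}$; for $t\in\QQ_p$ this is evaluated at the $p$-adic fractional part of $t$. For a subset $E$ of an abelian group and an integer $r\geq1$, we write $rE$ for the $r$-fold sumset.

Our first result assumes nothing about the sets beyond their size.

\begin{theorem}\label{thm:arb}
For every $\eps\in(0,1)$ there is $\gamma_0$ with the following property. Let $N\ge2$, and let $\cA$ and $\cB$ be arbitrary sets of integers, each contained in an interval of length $N$, with $|\cA|,|\cB|\ge N^\eps$. Then
$$
\sum_p\ \max_\chi|S_\chi(\cA,\cB)|\ll_\eps|\cA||\cB|,
$$
where the maximum is over all primitive characters to all moduli $p^\gamma$ with
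$$
\gamma\ge\gamma_0\qquad\text{and}\qquad N^\eps\le p^\gamma\le N^{1/\eps},
$$
and an empty maximum is zero.
\end{theorem}

Thus the sum over \emph{all} admissible primes is no larger, up to a constant, than the trivial bound for a single term. In particular, for every $\Delta>0$, all but $O_\eps(\Delta^{-1})$ primes satisfy $|S_\chi(\cA,\cB)|\le\Delta|\cA||\cB|$ for every such $\chi$.

\begin{remark}
The bound is best possible apart from the constant. If $\cA\subseteq1+q\ZZ$ and $\cB\subseteq q\ZZ$, then $\chi(a+b)=1$ for all pairs, and for $q\le N^{1/2}$ both sets can have about $N^{1/2}$ elements.
\end{remark}

For an individual modulus, concentration in residue classes must therefore be excluded. We say that a finitely supported probability measure $\mu$ on $\ZZ_p$ is \emph{$(\eps,\delta)$-dispersed modulo $q=p^\gamma$} if
\begin{equation}\label{eq:disp}
\mu(x+p^i\ZZ_p)\le q^\delta p^{-\eps i}\qquad(x\in\ZZ_p,\ 0\le i\le\eps\gamma).
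\end{equation}
A finite set is called dispersed if its uniform measure is. The condition only involves moduli up to $q^\eps$, and it can hold for sets of size about $q^{\eps^2}$.

\begin{theorem}\label{thm:ind}
For every $\eps\in(0,1)$ there are $\delta>0$ and $\gamma_0$ with the following property. Let $q=p^\gamma$ with any prime $p$ and $\gamma\ge\gamma_0$, and let $\cA,\cB\subseteq\ZZ$ be $(\eps,\delta)$-dispersed modulo $q$. Then for every primitive character $\chi$ modulo $q$ we have
$$
|S_\chi(\cA,\cB)|\le q^{-\delta}|\cA||\cB|.
$$
\end{theorem}

Both results rest on the following mean value theorem.

\begin{theorem}\label{thm:mv}
For $\eps,\eta\in(0,1)$ there is $d_0$ such that for every $d\ge d_0$ there are $s_0$, $\gamma_0$ and $\delta>0$ with the following property. Let $q=p^\gamma$ with $\gamma\ge\gamma_0$, let $\mu$ be $(\eps,\delta)$-dispersed modulo $q$, and let $s\ge s_0$. If $x_1,y_1,\ldots,x_s,y_s$ are independent with law $\mu$, then for any $c_1,\ldots,c_d\in\ZZ$ the system
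$$
\sum_{i=1}^s(x_i^l-y_i^l)\equiv c_l\pmod q\qquad(1\le l\le d)
$$
holds with probability at most $q^{-(1-\eta)d}$.
\end{theorem}

The degree has to be large in terms of $\eps$ and $\eta$, as one sees from an interval of length $q^{\eps^2}$. Korobov's argument needs an exponent larger than $d/2$. A direct use of decoupling or efficient congruencing~\cite{BDG,Woo} for a measure satisfying~\eqref{eq:disp} gives an exponent that is only a small multiple of $d$ when $\eps$ is small. Over the reals, convolutions of fractal measures on the parabola are studied in~\cite{OPP}, and Bourgain and Dyatlov~\cite{BD} use the sum-product phenomenon to bound nonlinear oscillatory integrals on limit sets. Our proof uses compactness, and we do not compute the constants.

\section{Applications}

Taking $N=P^\gamma$ in Theorem~\ref{thm:arb}, we obtain the estimate~\eqref{eq:paley} for almost all moduli with a fixed large exponent.

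\begin{corollary}
Let $\eps\in(0,\frac12)$ and $\gamma\ge\gamma_0(\eps)$. Let $P\ge2$, and let $\cA,\cB\subseteq[1,P^\gamma]$ be arbitrary sets with at least $P^{\eps\gamma}$ elements each. For all but $O_\eps(P^{1/2})$ primes $p\in(P,2P]$, every primitive character $\chi$ modulo $p^\gamma$ satisfies
$$
|S_\chi(\cA,\cB)|\le P^{-1/2}|\cA||\cB|.
$$
\end{corollary}

Next we consider integers with restricted digits, over which character sums are studied in~\cite{BCS}. Fix a base $g\ge2$ and a set of at least two digits. Let $\mathcal K_n$ be the set of numbers $\sum_{i<n}d_ig^i$ with all $d_i$ in that set.

\begin{corollary}
For $\eps\in(0,1)$ there are $\delta>0$ and $\gamma_0$, depending only on $\eps$ and $g$, such that
$$
\Bigl|\sum_{m\in\mathcal K_n}\chi(M+m)\Bigr|\le q^{-\delta}|\mathcal K_n|
$$
whenever $\chi$ is primitive modulo $q=p^\gamma$, $p\nmid g$, $\gamma\ge\gamma_0$, $g^n\ge q^\eps$ and $M\in\ZZ$.
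\end{corollary}

\begin{proof}
Put $k=\lfloor n/2\rfloor$, $\cA=M+\mathcal K_k$ and $\cB=g^k\mathcal K_{n-k}$. Let $p^i\le q^{\eps/2}$ and $r=\lfloor i\log p/\log g\rfloor$, so that $r\le k$. In either set, the residue modulo $p^i$ and the higher digits determine the $r$ lowest free digits. Hence each class has mass at most $2^{-r}\le2p^{-i\log2/\log g}$, and Theorem~\ref{thm:ind} applies.
\end{proof}

Finally, let $p$ be odd and let $\operatorname{ind}$ be the discrete logarithm to a primitive root modulo $q=p^\gamma$. For $1\le k\le q^{1/2}$ the character $n\mapsto\e(k\operatorname{ind}n/\varphi(q))$ has conductor $p^{\gamma-v_p(k)}\ge q^{1/2}$. So Theorem~\ref{thm:ind} and the Erd\H os--Tur\'an inequality give the following statement, after a reduction of $\delta$.

\begin{corollary}
For $\eps\in(0,1)$ there are $\delta>0$ and $\gamma_0$ as follows. Let $\gamma\ge\gamma_0$, let $\cA,\cB$ be $(\eps,\delta)$-dispersed modulo $q$, and let $R$ be the number of pairs $(a,b)\in\cA\times\cB$ with $p\nmid a+b$. For every interval $I\subseteq[0,1)$, the number of these pairs with $\operatorname{ind}(a+b)/\varphi(q)\in I$ is $|I|R+O_\eps(q^{-\delta}|\cA||\cB|)$.
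\end{corollary}

\section{Outline of the proof}

Theorem~\ref{thm:arb} follows from Theorem~\ref{thm:ind} by a counting argument in the spirit of the larger sieve~\cite{Larger}. Theorem~\ref{thm:ind} follows from Theorem~\ref{thm:mv} by Postnikov's formula and two applications of H\"older's inequality. Both deductions are in Section~\ref{sec:final}. The Balog--Szemer\'edi--Gowers theorem reduces Theorem~\ref{thm:mv} to a lower bound on the number of values taken by the first $d$ power sums; see Section~\ref{sec:mv}.

We count these values one range of $p$-adic digits at a time, as in the local entropy averages of Hochman and Shmerkin~\cite{HS}. The basic object is a \emph{block}. It is a family of signed sums of points whose first $K$ moments about a centre vary in a prescribed range of digits, and whose higher moments vanish there. Its \emph{density} is the proportion of the available digits that actually vary. Hermite interpolation shows that blocks with distinct centres are independent, so they can be combined with no loss of density (Lemma~\ref{lem:assembly}).

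A dispersed measure supplies a block of density $\eps/2$ among the first few digits. In Section~\ref{sec:gain} we raise the density by a fixed amount. To do so we isolate a single moment and apply the two-dimensional sum-product estimate of Section~\ref{sec:sp} to it and the next moment. Since only two moments are involved, the gain does not depend on $K$, and iteration brings the density close to $1$. In Section~\ref{sec:spread} we spread this density from a short range of digits to almost all of them.

\section{A sum-product lemma}\label{sec:sp}

We use the following result of Bourgain~\cite[Theorem~2]{B08}, in the form for measures given by Tang and Zhang~\cite[Section~1]{TZ}.

\begin{lemma}\label{lem:bourgain}
For every $\kappa>0$ there are $\kappa_0,\tau>0$ and integers $k,P_0$ with the following property. Let $P=p^n>P_0$, and let $\rho$ be a probability measure on $\ZZ/P\ZZ$ that gives mass less than $p^{-\kappa i}$ to each class modulo $p^i$ whenever $P^{\kappa_0}<p^i\le P$. If $z_1,\ldots,z_k$ are independent with law $\rho$ and $p\nmid c$, then $|\EE\,\e(cz_1\cdots z_k/P)|<P^{-\tau}$.
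\end{lemma}

The next lemma is a $p$-adic relative of Bourgain's projection theorem~\cite{B10}.

\begin{lemma}\label{lem:sp}
For every $\kappa\in(0,\frac14)$ there are $\eta>0$ and integers $r,n_0$ with the following property. Let $P=p^n$ with $n\ge n_0$, and let $\kappa\le f\le1-\kappa$. Let $\rho$ be a probability measure on $\ZZ/P\ZZ$ that gives mass at most $P^\eta p^{-\kappa i}$ to each class modulo $p^i$, for $0\le i\le n$. For each $x$ in its support, let $M_x\subseteq\ZZ/P\ZZ$ have at least $P^f$ elements, with a proportion at most $P^{-\kappa^2/4}$ in any class modulo $p^{\lceil\kappa n/2\rceil}$. Then the set
$$
E=\{(m,xm):x\in\operatorname{supp}\rho,\ m\in M_x\}
$$
satisfies $|r(E-E)|\ge P^{2f+\eta}$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of examples with $n\to\infty$ and $\eta\to0$ in which $|r(E-E)|\le P^{2f+o(1)}$ for every fixed $r$. Write $U\prec V$ if $U$ is covered by $P^{o(1)}$ translates of $V$. We represent residues by integers. In this proof $cU$ denotes a dilate, and sumsets in $\ZZ/P\ZZ$ are written out.

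Choose $x_0,x_1$ in the support with $v_p(x_0-x_1)=o(n)$. At a cost of $P^{o(1)}$ we restrict $\rho$ to a set $X$ on which $v_p(x-x_0)$ and $v_p(x-x_1)$ are constant and $o(n)$. For $i=0,1$ let $U_i$ be the image of $E-E$ under $(m,y)\mapsto y-x_im$. This map kills at least $P^f$ elements of $E$. Hence
$$
|U_i+U_i+U_i|\le P^{-f}|4(E-E)|\le P^{f+o(1)}.
$$
For $x\in X$ the set $(x-x_i)M_x$ lies in a translate of $U_i$ and has at least $P^{f-o(1)}$ elements. Ruzsa's covering lemma~\cite[Lemma~2.14]{TV} gives
$$
U_i+U_i\prec(x-x_i)(M_x-M_x)\subseteq U_i.
$$
Since $0\in U_i$, multiplying by $x-x_{1-i}$ gives $(x-x_{1-i})U_i\prec(x-x_i)U_{1-i}$. Fix $x_2\in X$. Using this relation at $x$ and at $x_2$, we find that
$$
(x-x_1)(x_2-x_0)U_0\prec(x-x_0)(x_2-x_1)U_0.
$$
The two multipliers have the same valuation, which is $o(n)$. Hence their ratio $z(x)$ is a $p$-adic unit, and $z(x)U_0\prec U_0$ uniformly for $x\in X$. As $U_0+U_0\prec U_0$, we also have $zU_0\prec U_0$ whenever $z$ is a sum of boundedly many products of boundedly many values $z(x)$. With $M=M_{x_2}$, the set $(x_2-x_0)(M+zM)$ lies in a translate of $U_0+zU_0$, so
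\begin{equation}\label{eq:smallsum}
|M+zM|\le P^{f+o(1)}.
\end{equation}

We have $v_p(z(x)-z(x'))=v_p(x-x')+o(n)$. Put $\theta=\kappa^2/8$. Then Lemma~\ref{lem:bourgain}, with $\kappa/2$ in place of $\kappa$, applies to the law of $z(x)$ modulo every power of $p$ between $P^\theta$ and $P$. Let $z$ be a sum of $\lceil1/(\theta\tau)\rceil$ independent copies of the $k$-fold product in that lemma. Its Fourier coefficients are at most $P^{-1}$, except at the frequencies of order below $P^\theta$, which number at most $P^\theta$. Thus $z$ takes each value with probability at most $2P^{\theta-1}$.

Let $m_1,\ldots,m_4$ be independent and uniform in $M$, and let $c_i$ be the probability that $m_1\equiv m_2\pmod{p^i}$. By~\eqref{eq:smallsum} and Cauchy's inequality, $m_1-m_2=z(m_3-m_4)$ has probability at least $P^{-f-o(1)}$. On the other hand, sorting by the valuation of $m_3-m_4$ shows that this probability is at most
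$$
2P^{\theta-1}\sum_{i=0}^nc_i^2p^i.
$$
For $i<\kappa n/2$ we have $c_i^2p^i/P\le P^{-f-\kappa/2}$. For the other $i$ we have $c_i\le P^{-\kappa^2/4}$ and $c_i\le p^{n-i}/|M|$, so $c_i^2p^i/P\le P^{-f-\kappa^2/4}$. The probability is therefore at most $P^{-f-\theta+o(1)}$, a contradiction.
\end{proof}

\section{Depths, blocks and layers}\label{sec:blocks}

In Sections~\ref{sec:blocks}--\ref{sec:spread} we fix $\eps\in(0,1)$ and an \emph{admissible sequence}. This is a sequence of triples $(p,\gamma,\mu)$ with $\gamma\to\infty$ in which $\mu$ is $(\eps,o(1))$-dispersed modulo $q=p^\gamma$. The prime may vary, and $p=q^{o(1)}$. We pass to subsequences freely. Real parameters are fixed along the sequence, and terms $o(1)$ are uniform in all points considered.

Put $\nu(z)=v_p(z)/\gamma$. For real $t$, congruence modulo $q^t$ means that the difference has $\nu\ge t$. Let
$$
B(x,t)=\{y\in\ZZ_p:\nu(y-x)\ge t\}.
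$$
A set $X\subseteq\operatorname{supp}\mu$ is \emph{large} if $\mu(X)=q^{-o(1)}$. Suppose that boundedly many positive integers of size $q^{O(1)}$ are attached to each point of a large set. After passing to a large subset, each of them is $q^{e+o(1)}$ with $e$ independent of the point. We use this without comment.

\begin{lemma}\label{lem:good}
There are a large set $X_0$, a constant $c=c(\eps)>0$ and a set of positive numbers, called \emph{good depths}, with the following properties.
\begin{itemize}
\item[(a)] For every $J\in(0,\eps/2]$ there are good depths $j$ and $j+w\le J$ with $cJ\le w\le j/3$.
\item[(b)] If $j$ is good and $X\subseteq X_0$ is large, there is a large $X'\subseteq X$ such that for $y\in X'$ the normalised restriction $\mu_y$ of $\mu$ to $X\cap B(y,j)$ satisfies
$$
\mu_y(B(x,j+t))\le q^{-\eps t/2+o(1)}\qquad(x\in\ZZ_p,\ 0\le t\le\eps/2).
$$
In particular, for each fixed $n$ the set $X\cap B(y,j)$ contains $n$ points whose differences have $\nu\le j+o(1)$.
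\end{itemize}
\end{lemma}

\begin{proof}
For $0\le i<i'\le\gamma$, the points $x$ with $\mu(x+p^{i'}\ZZ_p)<\gamma^{-3}p^{i-i'}\mu(x+p^i\ZZ_p)$ have measure at most $\gamma^{-3}$. Discard all such points. For the others, $\psi_x(t)=-\log_q\mu(B(x,t))$ satisfies
$$
0\le\psi_x(t')-\psi_x(t)\le t'-t+o(1)\qquad(0\le t\le t'\le1).
$$
Sort these points by the values of $\lfloor\gamma\psi_x(t)\rfloor$ at the multiples $t$ of $1/\lfloor\sqrt\gamma\rfloor$. There are $q^{o(1)}$ classes; let $X_0$ be the heaviest. Along a subsequence, $\psi_x$ converges uniformly, for $x\in X_0$, to a $1$-Lipschitz function $\psi$. We have $\psi(0)=0$ and $\psi(t)\ge\eps t$ on $[0,\eps]$.

Put $g(t)=\psi(t)-\eps t/2$. Call $j\in(0,\eps/2]$ good if $g(t)\ge g(j)$ for all $t\in[j,\eps]$. For (b), remove from $X$ the balls $B(y,j)$ in which $X$ has relative measure below $\mu(X)/2$. At least half of the mass of $X$ remains, and the stated bound follows from $\psi(j+t)-\psi(j)\ge\eps t/2$.

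For $0<z\le\eps^2/4$, let $j(z)$ be the largest $t\in[0,\eps]$ with $g(t)\le z$. It is good, and $g(j(z))=z$. Hence $z\le j(z)\le2z/\eps$, and $j(z')-j(z)\ge z'-z$ for $z'>z$. Put $M=\lceil12/\eps\rceil$ and $z_i=(1+i/M)\eps J/4$ for $0\le i\le M$. The numbers $j(z_i)$ lie in $[\eps J/4,J]$, and their gaps are at least $\eps J/(4M)$. Some gap is at most $J/M\le\eps J/12$. This proves (a).
\end{proof}

A \emph{divisor} of length $s$ is a formal sum $D=\sum_{i\le s}([a_i]-[a_i'])$ with $a_i,a_i'\in\operatorname{supp}\mu$. All lengths are bounded along the sequence. The moments of $D$ about $x$ are
$$
m_l(D,x)=\sum_{i\le s}\bigl((a_i-x)^l-(a_i'-x)^l\bigr)\qquad(l\ge1).
$$
We write $m_l$ when $D$ and the centre are clear. A change of centre is governed by
\begin{equation}\label{eq:shift}
m_l(D,y)=\sum_{k=1}^l\binom lk(x-y)^{l-k}m_k(D,x).
\end{equation}

A \emph{block} at $x$ on the interval $[a,a+W]$, of \emph{order} $K$ and \emph{density} $f$, is a set of divisors with two properties. First, for some fixed $\sigma>0$,
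\begin{equation}\label{eq:block}
\nu(m_l)\ge a\quad(l\le K),\qquad\nu(m_l)\ge a+W+(l-K-1)\sigma\quad(l>K).
\end{equation}
Second, $(m_1,\ldots,m_K)$ takes at least $q^{fKW-o(1)}$ values modulo $q^{a+W}$. We say that a block \emph{occurs} if there is one, with the same parameters, at every point of a large subset of $X_0$.

\begin{lemma}\label{lem:slice}
Let $j>0$, and let $\mathcal C$ be a nonempty set of divisors with
\begin{equation}\label{eq:cone}
\nu(m_l(D,y))\ge b+\max\{0,l-K\}\,j\qquad(l\ge1).
\end{equation}
Let $N(u)$ be the number of values of the sequence $(m_l(D,y))_{l\ge1}$ modulo $q^u$, for $D\in\mathcal C$. For $b\le u<u'$ there is a block at $y$ on $[u,u']$, of order $K+\lceil(u'-b)/j\rceil$, whose moments take at least $N(u')/N(u)$ values.
\end{lemma}

\begin{proof}
Some class modulo $q^u$ contains at least $N(u')/N(u)$ classes modulo $q^{u'}$. Take the differences of the divisors in that class. Then~\eqref{eq:block} holds with $\sigma=j$.
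\end{proof}

The same argument cuts a block of order $K$ into blocks of order $K$ on subintervals, with no loss in average density. By~\eqref{eq:shift}, the condition~\eqref{eq:cone} is unchanged when the centre moves within $B(y,j)$.

Now fix $j\ge0$ and $U>0$. A divisor has \emph{weight at least $t$} at $x$ if
$$
\nu(m_l(D,x))\ge\min\{U,t+lj\}\qquad(l\ge1).
$$
This condition is also unchanged when the centre moves within $B(x,j)$. Let $I=\{k,\ldots,k+r-1\}$ with $k\ge1$. A \emph{layer} at $x$ on $[t,t+w]$, with \emph{orders} $I$ and \emph{density} $e$, is a set of divisors of weight at least $t$ such that
$$
\nu(m_l)\ge\min\{U,t+w+lj\}\qquad(l\notin I),
$$
and such that $(m_l\bmod q^{t+w+lj})_{l\in I}$ takes at least $q^{erw-o(1)}$ values.

\begin{lemma}\label{lem:assembly}
Let $x_1,\ldots,x_n\in B(y,j)$ have differences with $\nu\le j+o(1)$. Suppose that at each of these points there are layers with parameters $(t_i,w_i,k_i,r_i,e_i)$, $1\le i\le L$, where $t_i+w_i\le t_{i+1}$. Let $0\le n_i\le n$, put $d_i=k_i+n_ir_i-1$, and assume that $t_i+w_i+d_ij\le U$ whenever $n_i>0$. Form all sums that contain, for each $i$, one divisor from the $i$th layer at each of $x_1,\ldots,x_{n_i}$. Then the moments about $y$ of these sums, of orders up to $\max d_i$, take at least
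$$
q^{\sum_ie_iw_in_ir_i-o(1)}
$$
values modulo $q^U$.
\end{lemma}

\begin{proof}
Fix a small $\theta>0$. In each layer keep a subset whose vectors $(m_l)_{l\in I}$ are distinct modulo $(q^{t+w+lj-\theta})_{l\in I}$. This costs a factor $q^{r\theta+o(1)}$. As $\theta$ is arbitrary, it suffices to show that different choices from these subsets give different values.

Suppose that two choices give the same value. Let $i$ be the first layer in which they differ, and drop the index $i$ from its parameters. Let $E_1,\ldots,E_n$ be the differences of the chosen divisors at $x_1,\ldots,x_n$ in this layer, and put $E=E_1+\cdots+E_n$. The later layers have weight at least $t+w$, so
$$
\nu(m_l(E,y))\ge t+w+lj\qquad(l\le d).
$$
Put $\pi=p^{\lceil j\gamma\rceil}$ and $\xi_h=(x_h-y)/\pi$. For a polynomial $F=\sum_{l\le d}F_lT^l$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\sum_{l=1}^dF_l\,\frac{m_l(E,y)}{\pi^l}=\sum_{h=1}^n\sum_{l=1}^d\frac{F^{(l)}(\xi_h)}{l!}\,\frac{m_l(E_h,x_h)}{\pi^l}.
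\end{equation}
Hermite interpolation for $F^{(k)}$, which has degree below $nr$, lets us make one of the numbers $F^{(l)}(\xi_h)/l!$ with $l\in I$, $h\le n$ equal to $1$ and the others equal to $0$. The denominators that arise are bounded integers and bounded powers of the differences $\xi_h-\xi_{h'}$. Thus $\nu(F_l)\ge-o(1)$.

The left side of~\eqref{eq:taylor} has $\nu\ge t+w-o(1)$, and so do all terms on the right with $l\notin I$. Hence $\nu(m_l(E_h,x_h))\ge t+w+lj-o(1)$ for all $l\in I$ and $h\le n$. By the choice of the subsets, the two choices agree in this layer. This is a contradiction.
\end{proof}

\section{Increasing the density of a block}\label{sec:gain}

\begin{proposition}\label{prop:gain}
For $\lambda\in(0,\frac12)$ there is $\eta_1=\eta_1(\eps,\lambda)>0$ with the following property. If a block of density $f\in[\eps/2,1-\lambda]$ occurs on an interval, then a block of density $f+\eta_1$ occurs on a subinterval.
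\end{proposition}

\begin{proof}
Let the given block have parameters $a,W,K,\sigma$, and let it occur on the large set $X$. Put $\kappa=\min\{\eps,\lambda\}/4$, and let $\eta,r$ be given by Lemma~\ref{lem:sp}. Let $\tau>0$ be small in terms of $\kappa$ and $\eta$, and put $T=\lceil1/\tau\rceil+2$. Let $\Lambda$ be an integer that is large in terms of all these data. Implied constants in this proof are absolute.

\medskip\noindent{\sc Step 1}: \emph{Isolating one moment.}
Put
$$
W_i=\Lambda^{-i}W,\qquad h=W_{KT},\qquad o_1=0,\qquad o_{k+1}=o_k+W_{(K-k)T}.
$$
A \emph{cell} is a pair $(k,t)$ with $1\le k\le K$ and $t\in(a+h\ZZ)\cap[a,a+W)$. It stands for the residue of $m_k$ modulo $q^{t+h}$. Order the cells by increasing $t-o_k$, breaking ties arbitrarily.

At $x\in X$, let $n_{k,t}$ be the largest number of residues in the cell $(k,t)$ among members of the block that agree in all earlier cells. The product of the $n_{k,t}$ is at least $q^{fKW-o(1)}$. Write $n_{k,t}=q^{\omega_k(t)h+o(1)}$, where $0\le\omega_k(t)\le1$, and regard $\omega_k$ as a step function. We fix $k$ such that $\omega=\omega_k$ has mean at least $f$ on $[a,a+W]$.

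Put $R=W_{(K-k)T}$ and $L=2W_{(K-k+1)T}$, so that $o_k\le L$. Taking differences, we obtain for each $t$ a set $\mathcal S_t$ of $n_{k,t}$ divisors. Their moments $m_k$ are distinct modulo $q^{t+h}$, they satisfy~\eqref{eq:block}, and
$$
\nu(m_l)\ge t-L\quad(l<k),\qquad\nu(m_k)\ge t,\qquad\nu(m_l)\ge\min\{a+W,t+R\}\quad(l>k).
$$

Divide $[a,a+W]$ into intervals of length $R$, and choose one on which $\omega$ has mean at least $f$. Divide it into $\Lambda$ equal parts. If the mean on some part is larger by more than $\tau$, pass to that part and repeat. This stops after at most $1/\tau$ steps, at an interval $[b,U]$ of length $V\le R$. Put $V'=V/\Lambda$. By the choice of $T$, we have $L\le V'$ and $V'$ is a multiple of $h$.

By discarding divisors we may multiply $\omega$ by a constant at most $1$. So we may assume that $\omega$ has mean exactly $f$ on $[b,U]$, and mean at most $f+\tau$ on each of the $\Lambda$ parts. For $b\le t<U$, the members of $\mathcal S_t$ satisfy
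\begin{equation}\label{eq:pure}
\nu(m_l)\ge t-V'\quad(l<k),\qquad\nu(m_k)\ge t,\qquad\nu(m_l)\ge U\quad(l>k).
\end{equation}

For an interval $H\subseteq[b,U]$, let $\Sigma_x(H)$ be the set of sums with one term from each $\mathcal S_t$ at $x$ such that $[t,t+h]\subseteq H$. The residue of $m_k$ modulo $q^u$ determines all the terms with $t+h\le u$.

\medskip\noindent{\sc Step 2}: \emph{Choice of scales.}
Apply Lemma~\ref{lem:good}(a) with $J=V\Lambda^{-1/2}$ to get good depths $j$ and $j_1=j+w$. Since $\Lambda$ is large, we have
$$
V'\le\tau w,\qquad3w\le j,\qquad Kj_1\le\tau V,\qquad j_1\le\sigma.
$$
A \emph{window} is an interval $[t,t+2w]$ with $t\in\{b+2w,b+4w,\ldots\}$ and $t+2w+j\le U$.

The function $f+\tau-\omega$ has a nonnegative integral on each of the $\Lambda$ parts, and these integrals add up to $\tau V$. Call a window \emph{regular} if the parts contained in it contribute at most $2\sqrt\tau\,w$. At most $\sqrt\tau\,V/(2w)$ windows are not regular. If $H$ is a subinterval of a regular window, then
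\begin{equation}\label{eq:regular}
|\Sigma_x(H)|\ge q^{f|H|-3\sqrt\tau\,w-o(1)}.
\end{equation}
Put $f_1=f-4\sqrt\tau$, so that $\kappa\le f_1\le1-\kappa$.

\medskip\noindent{\sc Step 3}: \emph{Two layers from a regular window.}
Let $X'$ be given by Lemma~\ref{lem:good}(b) for $X$ and the depth $j_1$. Fix $y\in X'$ and a regular window $[t,t+2w]$. Let $x\in X\cap B(y,j_1)$ and $D\in\Sigma_x([t,t+w])$. By~\eqref{eq:shift} and~\eqref{eq:pure},
\begin{equation}\label{eq:abouty}
\begin{aligned}
\nu(m_l(D,y))&\ge t-V'&&(l<k),\\
\nu(m_l(D,y))&\ge\min\{U,t+(l-k)j_1\}&&(l\ge k),
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:line}
\begin{aligned}
m_k(D,y)&\equiv m_k(D,x)&&\pmod{q^{t+w}},\\
m_{k+1}(D,y)&\equiv(k+1)(x-y)m_k(D,x)&&\pmod{q^{t+w+j_1}}.
\end{aligned}
\end{equation}

We apply Lemma~\ref{lem:sp} with $f_1$ in place of $f$ and $n=\lceil(t+w)\gamma\rceil-\lceil t\gamma\rceil$, so that $P=q^{w+o(1)}$. The measure $\rho$ is the image of $\mu_y$ under $x\mapsto(x-y)p^{-\lceil j_1\gamma\rceil}$. For each residue in its support we select one preimage $x$, and attach the set of values $m_k(D,x)p^{-\lceil t\gamma\rceil}$ with $D\in\Sigma_x([t,t+w])$. The hypothesis on $\rho$ is Lemma~\ref{lem:good}(b). The two hypotheses on the sets follow from~\eqref{eq:regular} with $H=[t,t+w]$ and $H=[t,t+\kappa w/2-V']$, because $f\ge2\kappa$ and $\tau$ is small.

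Let $\mathcal G$ be the set of sums of $r$ differences of these divisors $D$. By~\eqref{eq:line}, the pair $(m_k,m_{k+1})$ about $y$ takes at least $q^{(2f_1+\eta)w-o(1)}$ values on $\mathcal G$ modulo $(q^{t+w},q^{t+w+j_1})$.

Now put $\mathcal T=\mathcal G+\Sigma_y([t+w,t+2w])$. The second summand does not alter the residues just counted, and its moment $m_k$ takes at least $q^{f_1w}$ values modulo $q^{t+2w}$. So on $\mathcal T$ the pair $(m_k,m_{k+1})$ takes at least $q^{(3f_1+\eta)w-o(1)}$ values modulo $(q^{t+2w},q^{t+2w+j})$. All members of $\mathcal T$ satisfy~\eqref{eq:abouty}.

Let $m_k$ take $q^{e_1w+o(1)}$ values on $\mathcal T$ modulo $q^{t+w}$; then $e_1\ge f_1$. Put $t'=t-kj$. In view of~\eqref{eq:abouty} and the inequality $V'+2w\le j$, we have two layers at $y$ with respect to $j$ and $U$.
\begin{itemize}
\item The set $\mathcal T$ is a layer on $[t',t'+w]$ with orders $\{k\}$ and density $e_1$.
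\item The differences of members of $\mathcal T$ whose moments $m_k$ agree modulo $q^{t+w}$ form a layer on $[t'+w,t'+2w]$ with orders $\{k,k+1\}$ and density $e_2=(3f_1+\eta-e_1)/2$.
\end{itemize}
Their densities satisfy
\begin{equation}\label{eq:gain}
e_1+e_2=\tfrac12(3f_1+\eta+e_1)\ge2f_1+\eta/2.
\end{equation}

\medskip\noindent{\sc Step 4}: \emph{Assembly.}
We may assume that $e_1$, for each window, is independent of $y\in X'$. Apply Lemma~\ref{lem:good}(b) to $X'$ and the depth $j$. At each point of the resulting large set, apply Lemma~\ref{lem:assembly} to the layers of all regular windows. For both layers of the window $[t,t+2w]$, we take $n_ir_i$ to be the largest even integer $M_t\le(U-t)/j$. This is allowed since $2w\le j$. We have
$$
\sum_{t\ \mathrm{regular}}wM_t=\bigl(1+O(\sqrt\tau)\bigr)\frac{V^2}{4j}.
$$
All divisors used satisfy~\eqref{eq:cone}, by~\eqref{eq:block} and~\eqref{eq:pure}. With $N(u)$ as in Lemma~\ref{lem:slice}, it follows from~\eqref{eq:gain} that
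$$
\log_qN(U)\ge\bigl(f+\eta/4-O(\sqrt\tau)\bigr)\frac{V^2}{2j}-o(1),\qquad N(b)=1.
$$
Divide $[b,U]$ into $\lceil1/\tau\rceil$ equal intervals and apply Lemma~\ref{lem:slice} to each. The sum of length times order over the resulting blocks is $(1+O(\tau))V^2/(2j)$, since $Kj\le\tau V$. So one of them has density at least $f+\eta/4-O(\sqrt\tau)\ge f+\eta/5$, and on a large set it is the same one. We take $\eta_1=\eta/5$.
\end{proof}

\begin{corollary}\label{cor:dense}
For every $\lambda\in(0,\frac12)$, a block of density $1-\lambda$ occurs on a subinterval of $(0,\lambda]$.
\end{corollary}

\begin{proof}
Take $j,w$ from Lemma~\ref{lem:good}(a) with $j+w\le\lambda$, and apply part (b) to $X_0$ and $j$. At each point $x$ of the resulting set, the divisors $[x']-[x]$ with $x'\in X_0\cap B(x,j)$ form a block on $[j,j+w]$ of order $1$ and density $\eps/2$, with $\sigma=j$. Now apply Proposition~\ref{prop:gain} boundedly many times.
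\end{proof}

\section{Spreading a block}\label{sec:spread}

A \emph{chain} is a partition of an interval $[a,a+1]$ into finitely many intervals, together with blocks on them that occur on a common large set. Its \emph{mesh} is the largest length of these intervals. Let $f(t)$ be the density of the block that contains $a+t$. The \emph{defect} of the chain is
$$
G(u)=\int_0^u(1-f(t))\,dt\qquad(0\le u\le1).
$$

\begin{proposition}\label{prop:spread}
For every $\lambda\in(0,\frac12)$ there is a chain with $0<a\le\lambda$, mesh at most $\lambda$, and $G(1)\le3\lambda$.
\end{proposition}

\begin{proof}
Call $C>0$ \emph{attainable} if for every $\tau>0$ there is a chain with $0<a\le\lambda$ and mesh at most $\tau$ such that
\begin{equation}\label{eq:defect}
G(u)\le2\lambda u+Cu^2+\tau\qquad(0\le u\le1).
\end{equation}
It suffices to show that some $C$ is attainable, and that $C/2$ is attainable whenever $C$ is.

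Take the block of Corollary~\ref{cor:dense}, on $[a_0,a_0+W]$ say, and cut it into blocks of length at most $\tau$. Their defect $G_0$, measured from $a_0$, satisfies $G_0(W)\le\lambda W$. Let $u_0$ be a division point at which $G_0(u)-2\lambda u$ is maximal. Then $2\lambda u_0\le G_0(W)$, so $u_0\le W/2$. Start a chain at $a=a_0+u_0$, and continue it beyond $a_0+W$ by the blocks $\{0\}$ of density zero. We have $G(u)\le2\lambda u$ for $u\le W/2$, and $G(u)\le u\le2u^2/W$ otherwise. Thus $2/W$ is attainable.

Now suppose that a chain of mesh at most $\tau<1$ satisfies~\eqref{eq:defect}. Let its blocks have parameters $a_i,W_i,K_i,f_i,\sigma_i$, and let $K>\max K_i$. Choose a good depth $j\le\min\sigma_i$ with $(K+1)j\le\tau\min W_i$.

For any $U$, the $i$th block is a layer on $[a_i-Kj,a_i+W_i-Kj]$ with orders $\{1,\ldots,K_i\}$ and density $\max\{0,f_i-\tau\}$. Indeed, the valuation conditions follow from~\eqref{eq:block}. Each of the $K_i$ moments is now read at a precision lower by at most $Kj\le\tau W_i$, which accounts for the density.

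Put $M=\lceil1/\tau\rceil$ and $u_m=m/M$ for $0\le m\le M$. At each point $y$ of the large set given by Lemma~\ref{lem:good}(b), let $\mathcal C$ consist of all divisors of a suitable bounded length that satisfy~\eqref{eq:cone} with $b=a$. Define $F_m$ by
$$
N(a+u_m)=q^{F_m/j+o(1)},
$$
so that $0=F_0\le F_1\le\cdots\le F_M$. Apply Lemma~\ref{lem:assembly} with $U=a+u_m$ to the blocks with $a_i+W_i\le U$, taking $n_i$ maximal subject to $n_iK_ij\le U-a_i-W_i$. The resulting sums lie in $\mathcal C$, and we obtain
$$
F_m\ge\int_0^{u_m}(u_m-t)f(t)\,dt-O(\tau)=\frac{u_m^2}2-\int_0^{u_m}G(t)\,dt-O(\tau)\ge\Phi(u_m)-O(\tau).
$$
Here the implied constants are absolute and
$$
\Phi(u)=(1-2\lambda)u^2/2-Cu^3/3.
$$

By Lemma~\ref{lem:slice} there is a block on $[a+u_{m-1},a+u_m]$ of order at most $(u_m+\sqrt\tau)/j$. Its density $f_m'$ satisfies
$$
\frac{f_m'}M\ge\frac{F_m-F_{m-1}}{u_m+\sqrt\tau}.
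$$
These blocks form a new chain. The weights $1/(u_m+\sqrt\tau)$ are positive, decreasing and at most $\tau^{-1/2}$. So partial summation gives
$$
\sum_{m\le n}\frac{f_m'}M\ge\sum_{m\le n}\frac{\Phi(u_m)-\Phi(u_{m-1})}{u_m+\sqrt\tau}-O(\sqrt\tau).
$$
As $\tau\to0$, the right side differs from
$$
\int_0^{u_n}\frac{\Phi'(t)}t\,dt=(1-2\lambda)u_n-\frac C2u_n^2
$$
by a quantity that tends to zero, uniformly in $n$. Hence $C/2$ is attainable.
\end{proof}

\section{Proof of Theorem~\ref{thm:mv}}\label{sec:mv}

Write $\Gamma(x)=(x,x^2,\ldots,x^d)\in(\ZZ/q\ZZ)^d$. We first bound the size of sumsets.

\begin{proposition}\label{prop:growth}
For $\eps,\eta\in(0,1)$ there is $d_0$ such that for every $d\ge d_0$ there are $s$, $\gamma_0$ and $\delta>0$ with the following property. If $\gamma\ge\gamma_0$ and $A$ is the support of a measure that is $(\eps,\delta)$-dispersed modulo $q=p^\gamma$, then
$$
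|s\Gamma(A)-s\Gamma(A)|\ge q^{(1-\eta)d}.
$$
\end{proposition}

\begin{proof}
Put $\lambda=\eta/8$. A \emph{pattern} consists of an integer $s$, rationals $0\le u_0<\cdots<u_L\le1$, positive integers $K_1,\ldots,K_L$, and rationals $f_1,\ldots,f_L\ge0$ with
$$
\sum_{i=1}^Lf_i(u_i-u_{i-1})\ge1-6\lambda.
$$
Given $(p,\gamma,\mu)$, a point $x$ \emph{fits} the pattern if for every $i$ there is a set of divisors of length $s$ whose moments about $x$ satisfy two conditions. First, $\nu(m_l)\ge u_{i-1}$ for $l\le K_i$ and $\nu(m_l)\ge u_i$ for $l>K_i$. Second, $(m_1,\ldots,m_{K_i})$ takes at least $q^{f_iK_i(u_i-u_{i-1})}$ values modulo $q^{u_i}$.

Take the chain of Proposition~\ref{prop:spread} and discard the blocks that extend beyond $1$. Lower the endpoints and the densities slightly to rational values. This shows that every admissible sequence has a subsequence along which one fixed pattern is fitted by a point of the support.

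It follows that there is a finite set $\mathcal P$ of patterns such that, for $\gamma$ large and $\delta$ small, the support of every $(\eps,\delta)$-dispersed measure contains a point that fits a member of $\mathcal P$. Indeed, there are countably many patterns. If the first $n$ of them failed for some measure with $\gamma\ge n$ and $\delta=1/n$, for every $n$, these measures would form an admissible sequence contradicting the previous paragraph.

Let $K$ be the largest order in $\mathcal P$, and let $d\ge d_0=K/\lambda$. If the proposition fails for $d$, there is an admissible sequence with $|s\Gamma(A)-s\Gamma(A)|<q^{(1-\eta)d}$ eventually, for every fixed $s$. The points that fit no member of $\mathcal P$ eventually have measure below $1/2$, since otherwise we could apply the previous paragraph to the normalised restriction of $\mu$ to them. So along a subsequence one pattern is fitted on a set of measure $\gg1$. By~\eqref{eq:disp}, this set contains $d$ points whose differences have $\nu=o(1)$.

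The sets in the pattern are layers with respect to $j=0$ and $U=1$. Lemma~\ref{lem:assembly} with $y=0$ and $n_i=\lfloor d/K_i\rfloor$ gives, for some fixed $s$,
$$
|s\Gamma(A)-s\Gamma(A)|\ge q^{(1-6\lambda)(d-K)-o(1)}\ge q^{(1-7\lambda)d-o(1)}.
$$
This is a contradiction.
\end{proof}

We use the weighted Balog--Szemer\'edi--Gowers theorem in the following form; see~\cite[Section~1.4]{Tao}. There is an absolute constant $C$ such that, if $\rho$ is a symmetric probability measure on a finite abelian group and $\|\rho*\rho\|_2\ge\|\rho\|_2/Y$ with $Y\ge2$, then there is a symmetric set $H$ with three properties:
\begin{itemize}
\item $H+H$ is covered by at most $Y^C$ translates of $H$;
\item $|H|\le Y^C\|\rho\|_2^{-2}$;
\item some translate of $H$ has $\rho$-measure at least $Y^{-C}$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:mv}]
Take $d_0$, and then $s$ and $\delta_0$, from Proposition~\ref{prop:growth} with $\eta/2$ in place of $\eta$. Let $\delta>0$ satisfy $(C+1)\delta\le\delta_0$ and $(2s+1)C\delta\le\eta/2$, and let $\gamma$ be large.

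Let $\rho_0$ be the law of $\Gamma(x_1)-\Gamma(y_1)$, and put $\rho_{i+1}=\rho_i*\rho_i$. Since $q^{-d/2}\le\|\rho_i\|_2\le1$, there is $i\le d/\delta$ with $\|\rho_{i+1}\|_2\ge q^{-\delta}\|\rho_i\|_2$. Let $H$ be the set attached to $\rho_i$ and $Y=q^\delta$.

The law of $\Gamma(x_1)$ is a convolution factor of $\rho_i$. So there is a set $A'$ with $\mu(A')\ge q^{-C\delta}$ such that $\Gamma(A')$ lies in a translate of $H$. The normalised restriction of $\mu$ to $A'$ is $(\eps,\delta_0)$-dispersed. Therefore
$$
q^{(1-\eta/2)d}\le|s\Gamma(A')-s\Gamma(A')|\le|2sH|\le q^{(2s+1)C\delta}\|\rho_i\|_2^{-2}.
$$
Hence $\|\rho_{i+1}\|_\infty\le\|\rho_i\|_2^2\le q^{-(1-\eta)d}$. Further convolution does not increase the maximum, so any $s_0\ge2^{1+d/\delta}$ is admissible.
\end{proof}

\section{Proofs of Theorems~\ref{thm:ind} and~\ref{thm:arb}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
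Let $d_0$ be given by Theorem~\ref{thm:mv} for $\eps/2$ and $\eta=1/12$. Fix $\theta\in(0,\eps^2/16]$ with $\eps/(16\theta)\ge\max\{d_0,6\}$. Let $\delta\le\theta$ be small and let $\gamma$ be large. Put $i_0=\lceil\theta\gamma\rceil$.

We first decompose the uniform measure on $\cA$. Suppose that the part $\mu'$ not yet removed has mass at least $q^{-\delta}$. Among all classes $Z$ modulo $p^i$ with $i_0\le i\le\eps\gamma$, choose one that maximises $\mu'(Z)p^{\eps i/2}$, and remove $\mu'|_Z$ as a piece. Some class modulo $p^{i_0}$ has mass at least $q^{-\delta}p^{-i_0}$, so
$$
q^{-\delta}p^{-i_0}\le\mu'(Z)p^{\eps i/2}\le q^\delta p^{-\eps i/2}.
$$
Hence $i\le8\theta\gamma/\eps\le\eps\gamma/2$. Let $a$ be drawn from the normalised piece and let $a_0\in Z$. By maximality, the law of $(a-a_0)/p^i$ is $(\eps/2,0)$-dispersed modulo $q$. Decompose $\cB$ in the same way. The remainders contribute at most $2q^{-\delta}|\cA||\cB|$ to the sum.

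Consider two normalised pieces, on the classes $a_0\bmod p^i$ and $b_0\bmod p^{i'}$, and let $S$ be the expectation of $\alpha_a\beta_b\chi(a+b)$. We may assume that $p\nmid a_0+b_0$, for otherwise $S=0$. Put
$$
h=i+i',\qquad\xi=\frac{a-a_0}{p^i(a+b_0)},\qquad\zeta=\frac{b-b_0}{p^{i'}(a_0+b)}.
$$
Then
$$
\chi(a+b)=\chi(a+b_0)\,\chi(a_0+b)\,\overline\chi(a_0+b_0)\,\chi(1-p^h\xi\zeta).
$$
The first three factors can be absorbed into the weights. The map $(a-a_0)/p^i\mapsto\xi$ is a $p$-adic isometry, and similarly for $\zeta$. So the laws of $\xi$ and $\zeta$ are $(\eps/2,0)$-dispersed.

Postnikov's formula states that $\chi(1+z)=\e(cq^{-1}\log(1+z))$ for $z\in p^2\ZZ_p$, where $\log$ is the $p$-adic logarithm and $p\nmid c$ because $\chi$ is primitive. Put $d=\lceil\gamma/h\rceil$, so that $\max\{d_0,6\}\le d\le1/\theta$. For large $\gamma$ we have $lh-v_p(l)\ge\gamma$ for all $l>d$. Thus
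$$
\chi(1-p^h\xi\zeta)=\e\Bigl(\sum_{l=1}^d\frac{c_l\xi^l\zeta^l}{q_l}\Bigr),\qquad q_l=p^{\max\{0,\gamma-lh+v_p(l)\}},
$$
with $p$-adic units $c_l$. Each $q_l$ divides $q$, and
$$
Q=\prod_{l=1}^dq_l\ge\prod_{l=1}^{d-1}p^{\gamma-lh}\ge q^{d/2-1}\ge q^{d/3}.
$$
The formula $\langle X,Y\rangle=\sum_lc_lX_lY_l/q_l$ defines a perfect pairing on $\prod_l\ZZ/q_l\ZZ$.

Fix $s$ admissible in Theorem~\ref{thm:mv} for all $d$ in the above range. Let $X$ be a sum of $s$ independent copies of $\Gamma(\xi)-\Gamma(\xi')$, where $\xi'$ is an independent copy of $\xi$. Define $Y$ in the same way from $\zeta$. Two applications of H\"older's inequality give
$$
|S|^{2s}\le\EE_Y\bigl|\EE_\xi\,\e(\langle\Gamma(\xi),Y\rangle)\bigr|,\qquad|S|^{4s^2}\le\EE_{X,Y}\,\e(\langle X,Y\rangle).
$$
By Theorem~\ref{thm:mv}, each of $X$ and $Y$ takes any given value in $\prod_l\ZZ/q_l\ZZ$ with probability at most
$$
(q^d/Q)\,q^{-11d/12}=q^{d/12}/Q.
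$$
Cauchy's inequality and Parseval's identity now yield
$$
|S|^{4s^2}\le Q^{1/2}q^{d/12}/Q\le q^{-d/12}\le q^{-1/2}.
$$
Summing over the pieces, we obtain
$$
|S_\chi(\cA,\cB)|\le\bigl(2q^{-\delta}+q^{-1/(8s^2)}\bigr)|\cA||\cB|.
$$
Here $s$ does not depend on $\delta$. The theorem follows on taking $\delta\le1/(8s^2)$ and then replacing $\delta$ by $\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arb}]
Put $\eps_1=\eps^2/16$, and let $\delta<1$ be given by Theorem~\ref{thm:ind} for $\eps_1$. Put $\theta=\eps\delta/4$ and $\theta_1=\eps\theta/12$. If $\gamma_0$ is large, every prime that contributes to the sum satisfies $p\le N^{\theta_1}$, and we consider only such primes.

For an integer $k$ with $1\le k\le1/\theta$, let $r_{p,k}$ be the largest power of $p$ not exceeding $N^{k\theta}$. Then $r_{p,k}>N^{k\theta/2}$. Call $a\in\cA$ \emph{$k$-heavy at $p$} if its class modulo $r_{p,k}$ contains more than $N^{-\eps_1k\theta}|\cA|$ elements of $\cA$. There are at most $N^{\eps_1k\theta}$ such classes.

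Put $T=\lceil2/(k\theta)\rceil\le3/(k\theta)$. The residues modulo $r_{p,k}$ for $T$ distinct primes determine an element of $\cA$. So the number of elements that are $k$-heavy at $T$ or more primes is at most
$$
N^{\theta_1T}N^{\eps_1k\theta T}\le N^{3\theta_1/\theta+3\eps_1}\le N^{\eps/2}.
$$
Let $H_p(\cA)$ be the proportion of elements of $\cA$ that are $k$-heavy at $p$ for some $k$. It follows that
$$
\sum_pH_p(\cA)\le\sum_{k\le1/\theta}\Bigl(\frac3{k\theta}+N^{\theta_1-\eps/2}\Bigr)\ll_\eps1.
$$
The same holds for $\cB$.

Suppose that $H_p(\cA),H_p(\cB)\le1/2$, and remove the heavy elements from both sets. Let $q=p^\gamma$ be one of the moduli in the theorem, and let $p^i\le q^{\eps_1}$, so that $p^i\le N$. Choose $k\ge0$ with $N^{k\theta}\le p^i<N^{(k+1)\theta}$. If $k\ge1$, then $r_{p,k}\mid p^i$. In all cases, a class modulo $p^i$ contains a proportion at most
$$
2N^{-\eps_1k\theta}\le2N^\theta p^{-\eps_1i}\le q^\delta p^{-\eps_1i}
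$$
of either remaining set. So these sets are $(\eps_1,\delta)$-dispersed modulo $q$, and Theorem~\ref{thm:ind} gives
$$
\max_\chi|S_\chi(\cA,\cB)|\le\bigl(2H_p(\cA)+2H_p(\cB)+N^{-\eps\delta}\bigr)|\cA||\cB|.
$$
This bound is trivially true if $H_p(\cA)$ or $H_p(\cB)$ exceeds $1/2$. Summing over $p\le N^{\theta_1}$ completes the proof, since $\theta_1\le\eps\delta$.
\end{proof}

\end{document}
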